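# Sak's crossover in the planar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ising model on $\mathbb Z^2$ with nearest-neighbour coupling $1$ and a weak ferromagnetic tail $\lambda|x|^{-2-s}$. For all $s$ above a value strictly smaller than $7/4$, we prove that the critical two-point function decays with exponent $\eta=\max(1/4,\,2-s)$, as Sak predicted in 1973. At $s=7/4$ we find a logarithmic correction and compute its constant. For $s\ge 7/4$, the energy density and the spin correlations in smooth domains have the conformally covariant limits of the nearest-neighbour model.

## 1. Introduction

### 1.1. The model

The critical nearest-neighbour Ising model in the plane has a conformally covariant scaling limit. Hongler and Smirnov [HS13] proved this for the energy density, and Chelkak, Hongler and Izyurov [CHI15] for the spins. The proofs use exact solvability, but the limit should be universal. This paper is about where its universality class ends.

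We consider the formal Hamiltonian
$$-\sum_{x\sim y}\sigma_x\sigma_y-\sum_{\{x,y\}}J(x-y)\sigma_x\sigma_y .$$
The *tail* $J:\mathbb Z^2\to[0,\infty)$ is summable, is invariant under quarter turns, and vanishes for $|v|\le1$. Let $\beta_c$ be the inverse temperature above which there is spontaneous magnetization, and let $\langle\cdot\rangle$ be the plus state at $\beta_c$.

Suppose that $J(v)$ decays like $|v|^{-2-s}$, and write $\langle\sigma_0\sigma_x\rangle\approx|x|^{-\eta}$. Fisher, Ma and Nickel [FMN72] predicted that the short-range value $\eta=1/4$ gives way to $\eta=2-s$ as soon as $s<2$. Sak [Sak73] argued that it survives down to $s=7/4$. The question is still debated: the simulations of [LB02] support Sak, while those of [Pic12, MC25] do not.

### 1.2. The crossover

Set
$$\mathfrak b=\frac\pi8\left(\frac32-\sum_{n\ge1}\binom{3/4}{n}^{2}\Big(\frac1{4n-2}+\frac1{4n-1}\Big)\right)=0.4037\ldots$$
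For power laws, our main result is the following.

**Theorem.** *There is $\lambda_1>0$ with the following property. Let $0<\lambda\le\lambda_1$, $s\ge\frac74-\lambda_1$, and $J(v)=\lambda|v|^{-2-s}$ for $|v|>1$. Then, as $|x|\to\infty$,*
$$\langle\sigma_0\sigma_x\rangle\ \begin{cases}\sim\ \mathrm{const}\cdot|x|^{-1/4}&\text{if } s>7/4,\\[2pt] \sim\ \big(2\pi\mathfrak b\,\beta_c\lambda\,|x|^{1/4}\log|x|\big)^{-1}&\text{if } s=7/4,\\[2pt] \asymp\ |x|^{-(2-s)}&\text{if } s<7/4.\end{cases}$$
*For $s\ge7/4$, the suitably normalized energy density and spin correlations in $\mathcal C^1$ domains converge to those of the nearest-neighbour model.*

Precise and more general statements are in Section 1.4. The result is perturbative: we do not treat large $\lambda$. For $s<7/4$ we do not construct the scaling limit.

The logarithm was predicted in [BPR14]. Behan, Rastelli, Rychkov and Zan [BRRZ17] described the crossover by conformal perturbation theory, and our proof confirms their picture. The beta-function coefficient that they evaluated numerically, about $1.268$, agrees with $\pi\mathfrak b$. The law $\eta=2-s$ has been proved in and near the mean-field regime [CS15, LSW17]; see [Hut25] for percolation. We know of no earlier proof of the crossover itself at a non-Gaussian short-range critical point.

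For weak *finite-range* perturbations, universality of energy correlations is due to [GGM12, AGG23]. It was recently extended to spins and smooth domains in [OAI26a], which is the closest earlier work. That paper also averages bounded local functions by conditional expectations, tunes one thermal direction and follows marked sources. Our Propositions 5, 6 and 8 have counterparts there, and we give different proofs. Its flow is exponentially local and contracts to zero. Ours must carry polynomial tails, which are marginal or relevant when $s\le7/4$.

The proof has three main ingredients:

- sharp bounds on conditional expectations in the nearest-neighbour model;
- an exact renormalization map for polynomially decaying interactions, built from an interpolation in the spirit of Wegner [Weg74];
- a differential equation for the normalization of the spin field, obtained by adding the long bonds in order of length while staying critical.

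### 1.3. Notation

We write $|v|$ for the Euclidean norm. Distances between sites are taken in the sup norm. We set $\Lambda_r(x)=x+[-r,r]^2\cap\mathbb Z^2$ and $\Lambda_r=\Lambda_r(0)$, and $\partial V$ is the outer vertex boundary of $V$. A function of the spins is *even* or *odd* according to its behaviour under the global flip.

Let $\beta_0=\frac12\log(1+\sqrt2)$. For the nearest-neighbour model at $\beta_0$:

- $\mathbb E$ is the infinite-volume expectation;
- $\mathbb E_V^+$ is the expectation in $V$ with $+$ boundary condition;
- $\mathbb E_BF$ is the conditional expectation of $F$ given the spins outside $B$.

For an edge $a=xy$, set $\varepsilon_a=\sigma_x\sigma_y-\frac{\sqrt2}2$. Let $\bar\varepsilon_x$ be the average of $\varepsilon_a$ over the four edges at $x$. We use the following known results.

**(K1)** [HS13, CHI15, CHI21] We have $\mathbb E[\sigma_0\sigma_x]\sim\mathsf C|x|^{-1/4}$ for a constant $\mathsf C>0$. Let $\Omega$ be a Jordan domain and $\Omega_\delta=\mathbb Z^2\cap\delta^{-1}\Omega$. The $\mathbb E^+_{\Omega_\delta}$-correlation of $n$ spins and $m$ energies, multiplied by $\delta^{-n/8-m}$, converges to a conformally covariant limit, locally uniformly in distinct interior points. For one energy the limit is $\rho_\Omega/2\pi$, where $\rho_\Omega$ is the hyperbolic metric element. For spins we denote it by $\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_\Omega$. Transported to the half-plane, its square is
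$$\mathsf C^n2^{-n/2}\prod_j(2\,\mathrm{Im}\,z_j)^{-1/4}\sum_{\mu\in\{\pm1\}^n}\prod_{j<l}\Big|\frac{z_j-z_l}{z_j-\bar z_l}\Big|^{\mu_j\mu_l/2}.\tag{1.1}$$

**(K2)** [DHN11] In the critical FK representation, primal and dual crossings of rectangles of fixed shape have probability bounded below, uniformly in the scale and the boundary condition. Consequently, events separated by an annulus of fixed shape are independent up to constant factors.

For finite $V$, let $\mu_V^{\beta,J}$ be the measure with $\sigma=+1$ outside $V$ and weight
$$\exp\Big(\beta\sum_{x\sim y,\ \{x,y\}\cap V\neq\emptyset}\sigma_x\sigma_y+\sum_{\{x,y\}\subset V}J(x-y)\sigma_x\sigma_y\Big).$$
Long bonds leaving $V$ are thus omitted. The critical model in $V$ is $\langle\cdot\rangle_V=\mu_V^{\beta_c,\beta_cJ}$.

The proof uses scales $\ell_k=\ell_0L^k$, with $L$ and $\ell_0$ odd. We choose $L$ large, and then $\ell_0$ large. The constants $C,c$ depend on neither. The constants in $O(\cdot)$ and $\asymp$ may depend on both.

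### 1.4. Main results

The relevant feature of the tail is
$$S(r)=1+\sum_{|v|\le r}|v|^{7/4}J(v).$$
We call $J$ *admissible* if $S(2r)\le(1+\lambda_0)S(r)$ for all $r>0$, where $\lambda_0>0$ is a small absolute constant fixed in the proof. We call $S$ *slowly varying* if $S(2r)/S(r)\to1$.

**Theorem 1.** *If $J$ is admissible, the Gibbs state at $\beta_c$ is unique and*
$$\langle\sigma_0\sigma_x\rangle\asymp\frac1{|x|^{1/4}\,S(|x|)}.$$
*If $S$ is bounded, $|x|^{1/4}\langle\sigma_0\sigma_x\rangle$ has a positive limit. If $S$ is unbounded and slowly varying, $|x|^{1/4}S(|x|)\langle\sigma_0\sigma_x\rangle\to(\mathfrak b\beta_c)^{-1}$.*

**Theorem 2.** *Let $J$ be admissible and $S$ slowly varying. There are slowly varying positive functions $Z_\sigma(\delta)\asymp S(1/\delta)^{-1/2}$ and $Z_\varepsilon(\delta)$, constant if $S$ is bounded, with the following property. Let $\Omega$ be a $\mathcal C^1$ Jordan domain, let $a\in\Omega$, and let $z_1,\dots,z_n\in\Omega$ be distinct. Let $xy$ be an edge nearest to $a/\delta$, and $x_j$ a site nearest to $z_j/\delta$. Then, as $\delta\to0$,*
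$$\frac{\langle\sigma_x\sigma_y\rangle_{\Omega_\delta}-\langle\sigma_x\sigma_y\rangle}{\delta Z_\varepsilon(\delta)}\to\frac{\rho_\Omega(a)}{2\pi},\qquad \frac{\langle\sigma_{x_1}\cdots\sigma_{x_n}\rangle_{\Omega_\delta}}{(\delta^{1/8}Z_\sigma(\delta))^n}\to\langle\sigma_{z_1}\cdots\sigma_{z_n}\rangle_\Omega .$$

For $J=\lambda|v|^{-2-s}$ with $s\ge1$, we have $S(2r)/S(r)-1\le C(\lambda+(\frac74-s)_+)$. Moreover $S$ is bounded if $s>7/4$, equivalent to $2\pi\lambda\log r$ if $s=7/4$, and of order $r^{7/4-s}$ if $s<7/4$. This gives the theorem of Section 1.2.

### 1.5. The key theorem and proof of Theorems 1 and 2

**Theorem 3.** *For admissible $J$ there are $\beta_*(J)\in(0,1)$, $e_*\in\mathbb R$, and sequences $g_k\ge0$, $Z_k>0$, $Z'_k>0$ with the following properties. Write $\mu_V=\mu_V^{\beta_*,J}$.*

1. *The map $t\mapsto\beta_*(tJ)$ is continuous on $[0,1]$.*
2. *We have $g_k=O(\lambda_0)$. Moreover $g_k\to0$ if $S$ is slowly varying, and $\sum g_k<\infty$ if $S$ is bounded. Both $Z_{k+1}/Z_k$ and $Z'_{k+1}/Z'_k$ are $1+O(g_k)$.*
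3. *We have $Z_k^{-2}\asymp S(\ell_k)$. If $S$ is unbounded and slowly varying, $Z_k^{-2}\sim\mathsf C\mathfrak b\,S(\ell_k)$.*
4. *If $200\ell_K\le|x|<200\ell_{K+1}$ and $V$ is a large enough disc centred at $0$, then*
$$\mu_V[\sigma_0\sigma_x]=Z_K^2\big(\mathbb E_V^+[\sigma_0\sigma_x]+O(g_K\ell_K^{-1/4})\big).$$
5. *In the setting of Theorem 2, with $V=\Omega_\delta$ and $\ell_K\asymp1/\delta$,*
$$\mu_V\Big[\prod_j\sigma_{x_j}\Big]=Z_K^n\Big(\mathbb E^+_V\prod_j\sigma_{x_j}+o(\delta^{n/8})\Big),\qquad\mu_V[\sigma_x\sigma_y]=e_*+Z_K'\big(\mathbb E_V^+\varepsilon_{xy}+o(\delta)\big).$$

*Proof of Theorems 1 and 2.* The tails $tJ$, $0\le t\le1$, are admissible. By (1), there is $\beta$ with $\beta_*(\beta J)=\beta$. We apply Theorem 3 to $\beta J$, for which $S$ becomes $1+\beta(S-1)$.

By Griffiths' inequality, the correlations of $\mu_V$ lie between the free and plus ones. By (3) and (4), the free two-point function tends to zero. The free state is the average of the plus and minus states [Rao20]. Hence there is no spontaneous magnetization at $\beta$, and the Gibbs state is unique.

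Let $V\uparrow\mathbb Z^2$ in (4). For $\lambda_0$ small, (2), (3) and (K1) give the estimates of Theorem 1 at $\beta$. In particular the susceptibility is infinite, so $\beta=\beta_c$ by sharpness [ABF87]. Theorem 2 follows from (2), (5) and (K1); uniqueness identifies $e_*$ with $\langle\sigma_x\sigma_y\rangle$. ∎

### 1.6. Plan of the proof

The rest of the paper proves Theorem 3.

- Section 2 estimates conditional expectations in the nearest-neighbour model.
- Section 3 constructs the renormalization map and studies its linear part.
- Section 4 follows observables along the flow and then adds the long bonds.
- Appendix A proves the estimate for even functions, using fermions. Appendix B computes $\mathfrak b$.

## 2. Analysis of conditional expectations

### 2.1. Comparison across a buffer

The next lemma is a variant of [OAI26b, Lemma 2.2].

**Lemma 4.** *Consider an Ising ferromagnet on a finite graph, with arbitrary external fields. Let $\mathcal Z(u,u')$ be its partition function with spins $u,u'$ prescribed on disjoint sets $U,U'$. Let $q$ be the FK probability of $U\leftrightarrow U'$ in the zero-field model in which each of $U,U'$ is contracted to a vertex. Then*
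$$\Big|\log\frac{\mathcal Z(u,u')\mathcal Z(v,v')}{\mathcal Z(u,v')\mathcal Z(v,u')}\Big|\le8\operatorname{artanh}q .$$

*Proof.* Let $f(u,u')$ be this logarithm when $v$ and $v'$ are all minus. By the FKG lattice condition, $0\le f\le f(+,+)$. Contract $U$ and $U'$, and add fields at the two new vertices to cancel their effective fields. Their covariance is then $\tanh(f(+,+)/4)$. By [DSS23, Corollary 1.3], a covariance in any field is at most the zero-field correlation, which is $q$. The general logarithm is an alternating sum of four values of $f$. ∎

Frozen spins act as fields. By (K2), $q\le1-c$ when a critical annulus of fixed shape separates $U$ from $U'$. In that case, changing the spins on $U'$ changes the conditional law on $U$ by bounded factors, whichever other spins are frozen.

### 2.2. Odd functions

**Proposition 5.** *For odd local $F$, the limit $c_\sigma(F)=\lim_{D\uparrow\mathbb Z^2}\mathbb E_D^+F/\mathbb E_D^+\sigma_0$ exists. If $F$ depends on $\Lambda_r$, $\|F\|_\infty\le1$ and $R\ge r$, then*
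$$|c_\sigma(F)|\le Cr^{1/8},\qquad\|\mathbb E_{\Lambda_R}F\|_\infty\le C(r/R)^{1/8},\qquad\|\mathbb E_{\Lambda_R}(F-c_\sigma(F)\sigma_0)\|_\infty=o\big((r/R)^{1/8}\big).$$
*The last estimate holds as $R/r\to\infty$, uniformly in $r$ and $F$.*

*Proof.* We adapt Kesten's argument [Kes86]. Let $\phi_D$ be the wired FK measure. By (K1), (K2) and FKG,
$$\phi_D(\Lambda_r\leftrightarrow D^c)\le Cr^{1/8}\phi_D(0\leftrightarrow D^c)\qquad\text{for }D\supset\Lambda_{2r}.$$
Given the FK configuration, $F$ averages to zero unless $\Lambda_r\leftrightarrow D^c$. An arbitrary spin boundary condition conditions $\phi_D$ on a decreasing event. This proves the second bound. It also shows that $q(D)=\mathbb E_D^+F/\mathbb E_D^+\sigma_0$ is at most $Cr^{1/8}$ in modulus.

Let $\omega(m)$ be the oscillation of $q$ over finite $D\supset\Lambda_m$. Take $2r\le m<n$ and $D\supset\Lambda_{8n}$. Let $\Gamma$ be the outermost open circuit around $\Lambda_m$ in $\Lambda_n\setminus\Lambda_m$. By FKG and (K2), given any increasing event, $\Gamma$ fails to exist with probability at most $C(m/n)^c$. In that case put $\operatorname{int}\Gamma=\Lambda_m$. Conditioning on $\Gamma$ and the edges outside it gives
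$$\big|q(D)-\phi_D[q(\operatorname{int}\Gamma)\mid0\leftrightarrow D^c]\big|\le Cr^{1/8}(m/n)^c .$$

Given the edges in $\Lambda_n$, the probability of $0\leftrightarrow D^c$ is comparable to that of $0\leftrightarrow\partial\Lambda_{3n}$ multiplied by $\phi_D(\Lambda_{4n}\leftrightarrow D^c)$. The upper bound is (K2). The lower bound follows by gluing with two circuits and a crossing. Hence the laws $\phi_D(\cdot\mid0\leftrightarrow D^c)$ for different $D$ are comparable on $\Lambda_n$, and
$$\omega(8n)\le(1-c)\,\omega(m)+Cr^{1/8}(m/n)^c .$$
Iterating, $r^{-1/8}\omega(m)\to0$ uniformly as $m/r\to\infty$. In particular $c_\sigma(F)$ exists.

Finally, let $G$ depend on the spins outside $\Lambda_n$, with $|G|\le1$. Condition on $\Gamma$ again. A circuit not connected to $\Lambda_n^c$ contributes zero, so
$$\big|\mathbb E^+_{\Lambda_{2n}}[(F-c_\sigma(F)\sigma_0)G]\big|\le Cn^{-1/8}\big(\omega(m)+r^{1/8}(m/n)^c\big).$$
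This bounds $\mathbb E_{\Lambda_n}(F-c_\sigma(F)\sigma_0)$ in $L^1$. By Lemma 4, it bounds $\mathbb E_{\Lambda_{2n}}(F-c_\sigma(F)\sigma_0)$ in $L^\infty$. Take $m\approx\sqrt{rn}$. ∎

### 2.3. Even functions

**Proposition 6.** *There is a linear functional $c_\varepsilon$ on even local functions, invariant under translations and under every $\mathbb E_B$, with $c_\varepsilon(1)=0$ and $c_\varepsilon(\varepsilon_a)=1$. If $F$ is even, depends on $\Lambda_r$, $\|F\|_\infty\le1$ and $R\ge r$, then*
$$|c_\varepsilon(F)|\le Cr,\qquad\|\mathbb E_{\Lambda_R}F-\mathbb EF\|_\infty\le C\frac rR,\qquad\|\mathbb E_{\Lambda_R}(F-c_\varepsilon(F)\bar\varepsilon_0)-\mathbb EF\|_\infty\le C\Big(\frac rR\Big)^2.$$
*If $F$ is invariant under quarter turns, the last bound improves to $C(r/R)^3$.*

The proof is in Appendix A.

**Corollary 7.** *Let $F$ be even, depend on $\Lambda_r(x)\cup\Lambda_r(y)$, and satisfy $\|F\|_\infty\le1$. Let $B$ be the union of two boxes at distance more than $2$, containing $\Lambda_R(x)$ and $\Lambda_R(y)$ respectively. For a linear functional $c_{\sigma\sigma}$ with $|c_{\sigma\sigma}(F)|\le Cr^{1/4}$,*
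$$\operatorname{osc}\mathbb E_BF\le C(r/R)^{1/4},\qquad\operatorname{osc}\mathbb E_B\big(F-c_{\sigma\sigma}(F)\sigma_x\sigma_y\big)=o\big((r/R)^{1/4}\big).$$

*Proof.* Split $F$ into a part even in each group of variables and a part odd in each. Apply Proposition 6 twice to the first part and Proposition 5 twice to the second. Let $c_{\sigma\sigma}$ be $c_\sigma\otimes c_\sigma$, centred at $x$ and $y$, applied to the second part. ∎

### 2.4. Functions near the boundary

**Proposition 8.** *Let $\ell\ge\ell_0$, and freeze the spins outside $V$ to $+1$. Suppose that $V\cap\Lambda_{L\ell}(y)$ lies in a half-plane whose boundary passes within $2\ell$ of $y$. If $F$ depends on $V\cap\Lambda_{20\ell}(y)$, then*
$$\operatorname{osc}\mathbb E_{V\cap\Lambda_{L\ell/2}(y)}F\le CL^{-5/3}\operatorname{osc}F .$$

*Proof.* Assume $0\le F\le1$. We first reduce to increasing functions. Let $P(\cdot\mid\xi)$ be the law on $V\cap\Lambda_{20\ell}(y)$ given the spins $\xi$ outside $\Lambda_{40\ell}(y)$. Put $m(\xi)=\log\big(P(+\mid\xi)/P(-\mid\xi)\big)$. This function is increasing, and has bounded oscillation by Lemma 4.

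For $\xi\ge\xi'$, the function $\log\big(P(u\mid\xi)/P(u\mid\xi')\big)$ is increasing in $u$, with oscillation $m(\xi)-m(\xi')$. This quantity therefore bounds the total variation distance between the two laws. So $P(F\mid\xi)+m(\xi)$ is increasing. It thus suffices to treat an increasing function $f$ of the spins in $\Lambda_{41\ell}(y)$, with values in $[0,1]$.

The extreme boundary conditions on $V\setminus\Lambda_{L\ell/2}(y)$ are all plus and all minus. Under the latter, explore the minus cluster of the boundary. If it avoids $\Lambda_{42\ell}(y)$, the conditional mean of $f$ is at least its mean under the plus condition. Hence the oscillation is at most the probability that the cluster meets this box.

By monotonicity, this probability increases if we pass to a half-disc of radius $L\ell/4$, with plus spins on the diameter and minus spins on the arc. There the event forces the Dobrushin interface to come within $C\ell$ of the centre. The interface converges to $\mathrm{SLE}_3$ as $\ell\to\infty$ [CDHKS14], and the limiting probability is at most $CL^{-5/3}$ [AK08]. Compactness gives uniformity in the direction of the diameter. ∎

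## 3. Analysis of the renormalization map

### 3.1. Families and norms

We work either in $V=\mathbb Z^2$ or in a finite $V$ with plus spins outside. A *label* at scale $k$ is a finite nonempty set $X\subset\mathbb L_k=\ell_k\mathbb Z^2$. A *family* $H=(H_X)$ assigns to each label a function of the spins of $V$ within distance $8\ell_k$ of $X$. We write $\overline H=\sum_XH_X$ and $(\Pi H)_X=H_X-\mathbb EH_X$. We call $H$ *centred* if $\Pi H=H$.

Fix a *range index* $h\in\{0,1,\dots,\infty\}$. Put $A=L^{1500}$ and
$$\psi_k(t)=\Big(\frac t{\ell_k}\Big)^{3/2}\max\Big(1,\frac t{\ell_{k\vee h}}\Big)^{1/2},\qquad w(X)=\min_{\mathcal T}\prod_{xy\in\mathcal T}A\,\psi_k(\operatorname{dist}(x,y)),$$
where $\mathcal T$ runs over the spanning trees of $X$. Define
$$\|H\|_a=\sum_{X\ni0}e^{a(|X|-1)}\,w(X)\sup_{x\in\mathbb L_k}\|H_{X+x}\|_\infty,\qquad\|H\|=\|H\|_0 .$$
These norms decrease as $h$ increases. All estimates below are uniform in $h$. Set $\vartheta_k=L^{-3/2}$ for $k<h$, and $\vartheta_k=L^{-2}$ for $k\ge h$.

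### 3.2. Reblocking

Write $\ell=\ell_k$ and $\ell'=\ell_{k+1}$. Let $U$ be uniform in $\mathbb L_k\cap\Lambda_{\ell'/2}$, and let $[x]$ be the point of $\mathbb L_{k+1}$ nearest to $x+U$. Given a label $X$, choose uniformly a maximal subset $Y\subset X$ with mutual distances at least $6\ell'$, and put $\hat X=[Y]$. Then $|\hat X|=|Y|$, and every point of $X$ is within $7\ell'$ of $\hat X$.

**Lemma 9.** *We have*
$$e^{3(|\hat X|-1)}w(\hat X)\le(C\vartheta_k)^{|\hat X|-1}L^{-8(|X|-|\hat X|)}\,w(X).$$

*Proof.* Send each $x\in X$ to a point of $\hat X$ within $7\ell'$, with each $y\in Y$ sent to $[y]$. The image of an optimal tree for $X$ contains a spanning tree of $\hat X$.

An edge of length at least $6\ell'$ is stretched by a factor at most $4$, so its weight is multiplied by at most $16\vartheta_k$. A shorter edge has an image with $\psi_{k+1}\le400\le400L^2\vartheta_k$. Such an edge has an endpoint in $X\setminus Y$, and each point of $X\setminus Y$ accounts for at most $27^2$ distinct images. The factor $A^{|\hat X|-|X|}$ pays for the resulting powers of $L$. ∎

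A class of labels modulo $\mathbb L_k$ splits into $L^2$ classes modulo $\mathbb L_{k+1}$. So moving each $H_X$ to $\hat X$ multiplies its contribution to the norm by at most $L^2$ times the factor in Lemma 9. Let $\hat H$ be the resulting family, averaged over the random choices.

If $X$ is a singleton, or a pair at distance at least $6\ell'$, put $B=V\cap\bigcup_{x\in\hat X}\Lambda_{2\ell'}(x)$. Otherwise put $B=\emptyset$. Define $\mathcal LH$ like $\hat H$, with $H_X$ replaced by $\mathbb E_BH_X$.

### 3.3. The exact step

**Proposition 10.** *There is a map $R$ from families at scale $k$ to families at scale $k+1$ with the following properties. It is bounded and analytic from a ball of $\|\cdot\|$ into $\|\cdot\|_1$, uniformly in $k$, $h$ and $V$. It satisfies $R(0)=0$ and $R'(0)=\mathcal L$. If $V$ is finite and $H$ is real with finitely many terms, then*
$$\mathbb E_V^+e^{\overline H}=\mathbb E_V^+e^{\overline{R(H)}}.$$

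*Proof.* Set $W_t=(1-t)\hat H+\int_0^tG_u\,du$. We want $\overline{G_t}$ to be the sum over $X$, averaged over the random choices, of
$$\frac{\mathbb E_B[H_Xe^{\overline{W_t}}]}{\mathbb E_B[e^{\overline{W_t}}]}=\sum_{m\ge0}\frac1{m!}\sum_{Y_1,\dots,Y_m}\mathbb E_B[H_X;W_{t,Y_1};\dots;W_{t,Y_m}].\tag{3.1}$$
Semicolons denote joint cumulants. Terms with $m\ge1$ vanish unless $B\neq\emptyset$ and every $Y_j$ has a point within $10\ell'$ of $\hat X$. We give each term the label $\hat X\cup Y_1\cup\dots\cup Y_m$. This yields an equation for families,
$$G_t=\mathcal LH+\sum_{m\ge1}\mathcal N_m(H;W_t,\dots,W_t).\tag{3.2}$$

A cumulant in (3.1) is at most $8^mm!$ times the product of the sup norms. The weight of its label is at most $w(\hat X)\prod_j100A\,w(Y_j)$. For $m\ge1$, the size of its label is at most $3\sum_j|Y_j|$. Let $\|\cdot\|'_a$ be $\|\cdot\|_a$ with an extra factor $|X|$. Then, for $1\le a\le2$,
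$$\|\mathcal N_m(H;W^1,\dots,W^m)\|_a\le O(1)^m\,\|H\|\sum_j\|W^j\|_a'\prod_{l\ne j}\|W^l\|_a .$$

Give $G$ the norm $[\![G]\!]=\int_0^1\|G_t\|_{2-t}\,dt$. Since $\int_u^1|X|e^{(2-t)(|X|-1)}dt\le2e^{(2-u)(|X|-1)}$, we have
$$\sup_t\|W_t\|_{2-t}+\int_0^1\|W_t\|'_{2-t}\,dt\le2\|\hat H\|_3+3[\![G]\!].$$
So the right side of (3.2) is a convergent power series in $(H,G)$, and all its terms except $\mathcal LH$ are at least quadratic. For small $H$, iteration gives a unique small solution, analytic in $H$. Put $R(H)=W_1$.

In finite volume, the left side of (3.1) is the conditional expectation of $H_X$ under $\mathbb E_V^+$ tilted by $e^{\overline{W_t}}$. Therefore
$$\frac d{dt}\mathbb E_V^+e^{\overline{W_t}}=\mathbb E_V^+\big[(\overline{G_t}-\overline H)e^{\overline{W_t}}\big]=0.\qquad∎$$

The map $R$ does not depend on $h$. On $\mathbb Z^2$ it commutes with the spin flip, quarter turns and translations by $\mathbb L_{k+1}$.

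Call a label *interior* if its $10\ell_k$-neighbourhood lies in $V$. Labels only grow in (3.2). Hence, if a family in $V$ and a family on $\mathbb Z^2$ agree on interior labels, so do their images.

### 3.4. Trajectories

Let $T$ be the family at scale $0$ with $T_{\{x\}}=2\sum\bar\varepsilon_y$, summed over the sites $y$ whose nearest point of $\mathbb L_0$ is $x$. Give each bond $J(y-y')\sigma_y\sigma_{y'}$ the label formed by the points of $\mathbb L_0$ nearest to $y$ and $y'$. The *trajectory* of $(\beta,J)$ is
$$H_0=\Pi\big((\beta-\beta_0)T+\text{bonds}\big),\qquad H_{k+1}=\Pi R(H_k).$$
The measure $\mu_V^{\beta,J}$ gives a trajectory $H_k^V$ in the same way, which agrees with $H_k$ on interior labels.

The families $H_k$ are *symmetric*: they are centred, even, and covariant under quarter turns and translations by $\mathbb L_k$. We say that $(\beta,J)$ is *controlled* by $(g_k)$ if
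$$\|H_k\|\le g_k\le g_*,\qquad\tfrac12g_k\le g_{k+1}\le2g_k\qquad\text{for all }k.$$
Here $g_*$ is a small constant, chosen after $L$ and $\ell_0$.

**Lemma 11.** *Let $h<\infty$. Let $\gamma_k>0$ be weights with $\gamma_{k+1}/\gamma_k\in[L^{1/3},L^{1/2}]$ for $k<h$, and $\gamma_{k+1}/\gamma_k\in[\frac18,1]$ for $k\ge h$. Let $\mathcal A_k=\mathcal L+O(g_*)$ be linear maps of symmetric families, and let $f_k$ be symmetric with $\|f_k\|\le\gamma_k$. Then there is a unique $b$ for which*
$$G_0=bT+f_0,\qquad G_{k+1}=\mathcal A_kG_k+f_{k+1}$$
*stays bounded. It satisfies $b=O(\gamma_0)$ and $\|G_k\|=O(\gamma_k)$.*

*Proof.* Put $u(G)=c_\varepsilon(G_{\{0\}})/\ell_k$, so that $|u(G)|\le C\|G\|$. Suppose that $G$ is symmetric and $u(G)=0$. Apart from the factor $L^2$, the map $\mathcal L$ gains:

- $CL^{-3}$ on singletons, by the last part of Proposition 6;
- $C\vartheta_kL^{-1/4}$ on distant pairs, by Lemma 9 and Corollary 7;
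- $CL^{-3}$ on all other labels, by Lemma 9.

Hence
$$\|\mathcal LG\|\le CL^{7/4}\vartheta_k\|G\|.\tag{3.3}$$
This is where the exponent $7/4$ enters.

Let $T_k=\mathcal L^kT/2\ell_k$. By Proposition 6, $u(T_k)=1$, and $\|T_k\|\le C$ for $k\ge1$. Also $\mathcal LT_k=LT_{k+1}$. Write $G_k=u_kT_k+G'_k$ with $u(G'_k)=0$.

When $\mathcal A_k=\mathcal L$, the system is triangular. We solve for $G'_k$ forwards. The factor in (3.3) is $CL^{1/4}$ for $k<h$ and $CL^{-1/4}$ for $k\ge h$, so $\|G_k'\|=O(\gamma_k)$. Then $u_{k+1}=Lu_k+O(\gamma_k)$ has a unique bounded solution, and it is $O(\gamma_k)$. This determines $b$. A Neumann series treats general $\mathcal A_k$. Uniqueness follows by using weights that are constant from $h$ on. ∎

### 3.5. Domains

Call $V$ *$K$-flat* if the following holds for every $k<K$ and $y\in\partial V$. There is a half-plane bounded by a line through $y$ that contains the same sites of $\Lambda_{10\ell_{k+1}}(y)$ as $V$, except within distance $\ell_k$ of the line. If $\Omega$ is $\mathcal C^1$, then $\Omega_\delta$ is $K$-flat whenever $\delta\ell_K$ is small enough.

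**Lemma 12.** *If $(\beta,J)$ is controlled and $V$ is $K$-flat, then $\|H_k^V\|=O(g_k)$ for $k\le K$.*

*Proof.* At $k=0$, each term is a combination of $O(1)$ monomials, so $\|H^V_0\|=O(\|H_0\|)$. By induction, labels carrying nonzero terms lie within $2\ell_k$ of $V$. Interior labels contribute at most $CL^2g_k$ to $\|\Pi\mathcal LH^V_k\|$. The remaining labels have a point within $11\ell_k$ of $\partial V$, and are of three kinds.

- *Singletons.* By flatness, at most $CL$ of them go to a given new label. Proposition 8 gives a total factor $CL^{-2/3}$.
- *Distant pairs.* For fixed $U$, a translation class of pairs goes to at most four new classes. Each new label comes from at most $CL$ non-interior translates. The factor is $CL\vartheta_k\le CL^{-1/2}$.
- *Other labels.* Lemma 9 gives the factor $CL^{-1}$.

Including the quadratic remainder, $\|H^V_{k+1}\|\le\frac14\|H_k^V\|+O(g_k)$. ∎

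## 4. Convergence of the flow

### 4.1. Sources

A *source* is a spin $\sigma_z$, an energy $\varepsilon_a$, or a bond $\sigma_z\sigma_{z+v}$. For an energy, let $z$ be an endpoint of $a$. For a bond we assume $200\ell_h\le|v|<200\ell_{h+1}$ and consider only $k\le h$. The *marked sites* are $z$ and, for a bond, also $z+v$. In the three cases set
$$\Delta=\tfrac18,\ 1,\ \tfrac14,\qquad a_k=\ell_k^{-1/8},\ \ \ell_k^{-1},\ \ A\psi_k(|v|)\ell_k^{-1/4}.$$

Given a source $O$, add $t(O-\mathbb EO)$ to $H_0$, on the label nearest to its marked sites. Let $D_k=\partial_tH_k|_{t=0}$, so that
$$D_{k+1}=\mathcal A_kD_k,\qquad\mathcal A_k=\Pi R'(H_k).$$
On $\mathbb Z^2$, the family $D_k$ has the parity of $O$. Each of its labels has a point within $8\ell_k$ of each marked site. For families localized in this way we use the norm
$$|D|=\sum_X|X|\,w(X)\|D_X\|_\infty,\qquad\|D\|\le|D|\le C\|D\|_1 .$$
In this norm, reblocking costs no factor $L^2$. By Cauchy's estimates, $\mathcal A_k=\mathcal L+O(g_k)$ along a controlled trajectory.

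Call a label *minimal* if it has only one point for each marked site. Put $\varphi_k=\mathcal L^kD_0$. This family lives on minimal labels. Its sum $\overline{\varphi_k}$ is an average of conditional expectations of $O-\mathbb EO$ over boxes around the marked sites.

**Lemma 13.** *If $(\beta,J)$ is controlled, then $D_k=Z_k^O(\varphi_k+Q_k)$, where*
$$|Q_k|=O(g_ka_k),\qquad Z^O_0=1,\qquad Z^O_{k+1}=Z^O_k(1+O(g_k)).$$

*Proof.* Let $k\ge1$. For a localized centred family $D$ of the right parity, let $c_k(D)$ be the sum over minimal labels of $c_\sigma(D_X)$, $c_\varepsilon(D_X)$ or $c_{\sigma\sigma}(D_X)$, the functionals being centred at the marked sites. By Section 2, $|c_k(D)|\le C|D|/a_k$, $|\varphi_k|\le Ca_k$ and $c_k(\varphi_k)=1$. We claim that $N_kD=\mathcal LD-c_k(D)\varphi_{k+1}$ satisfies
$$\frac{|N_kD|}{a_{k+1}}\le\frac1{100}\,\frac{|D|}{a_k}.\tag{4.1}$$

By Lemma 9, non-minimal labels gain $CL^{-3/2}$, or $CL^{-3}$ for a bond. This is $o(a_{k+1}/a_k)$ as $L\to\infty$.

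On a minimal label, Propositions 5 and 6 and Corollary 7 let us replace $\mathbb E_BD_X$ by the corresponding multiple of $\mathbb E_BO-\mathbb EO$, with relative error $o(1)$. With probability at least $1-C/L$ over $U$, each point of the label has the same image as its marked site. So $\mathcal LD=c_k(D)\Phi+o(a_{k+1}|D|/a_k)$ for a family $\Phi$ independent of $D$. Taking $D=\varphi_k$ shows that $\Phi=\varphi_{k+1}+o(a_{k+1})$. This proves (4.1).

Now put $Q_0=0$ and $c_0=N_0=0$, and define
$$Z^O_{k+1}=Z^O_k\big(1+c_k(Q_k)\big),\qquad Q_{k+1}=\frac{N_kQ_k+(\mathcal A_k-\mathcal L)(\varphi_k+Q_k)}{1+c_k(Q_k)}.\tag{4.2}$$
The identity and the bounds follow by induction. ∎

### 4.2. Correlations

**Proposition 14.** *Let $(\beta,J)$ be controlled, and let $V$ be $K$-flat with diameter $O(\ell_K)$. Let $O_1,\dots,O_n$ be $n$ spins, or one energy, or one bond with $K=h$. Suppose that the marked sites are at distance at least $100\ell_K$ from each other and from $V^c$. Suppose also that $n\le2$ or $g_k\to0$. Then*
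$$\mu_V^{\beta,J}\Big[\prod_jO_j\Big]=m+\prod_jZ_K^{O_j}\cdot\Big(\mathbb E_V^+\prod_jO_j+O(g_K\ell_K^{-n\Delta})\Big).$$
*The number $m$ does not depend on $V$. It is zero for spins, and does not depend on $K$ for an energy. For $n>2$, the implicit constant may depend on $n$ and $(g_k)$.*

*For two spins at distance $O(\ell_K)$, the estimate also holds uniformly in all larger discs centred at one of them.*

*Proof.* Insert the sources in $H^V_0$ with parameters $t_j$. By Proposition 10,
$$\log\mathbb E_V^+e^{\overline{H_0^V}}=\sum_{k<K}\mathbb E\,\overline{R(H_k^V)}+\log\mathbb E_V^+e^{\overline{H^V_K}}.\tag{4.3}$$
For $P\subset\{1,\dots,n\}$, let $M^P$ be the mixed derivative at $t=0$, in the variables $(t_j)_{j\in P}$, of $\sum_{k<K}\mathbb E\overline{R(H^V_k)}+\overline{H^V_K}$. Let $\tilde{\mathbb E}$ be $\mathbb E_V^+$ tilted by $e^{\overline{H_K^V}}$ at $t=0$. Then
$$\mu^{\beta,J}_V\Big[\prod_j(O_j-\mathbb EO_j)\Big]=\tilde{\mathbb E}\Big[\sum_\pi\prod_{P\in\pi}M^P\Big],\tag{4.4}$$
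where $\pi$ runs over the partitions of $\{1,\dots,n\}$.

Iterating Lemma 9 shows that a label at scale $k$ with $p$ points at mutual distances at least $50\ell_K$ has
$$w(X)\ge(cL^{3/2})^{(p-1)(K-k)}.\tag{4.5}$$

*One source.* Minimal labels are interior, so $D_k^V=D_k$ on them. The rest of $D_k^V$ is contracted by $\Pi\mathcal L$ at a rate $o(a_{k+1}/a_k)$, as above, and is fed only by the operator $\Pi(R'(H_k^V)-\mathcal L)=O(g_k)$. Hence $D_k^V=Z^O_k(\varphi_k+O(g_ka_k))$.

The constants $\mathbb E\overline{R'(H_k^V)D_k^V}$ agree with their analogues on $\mathbb Z^2$, except for the contribution of non-interior labels. Such a label has an additional point near $V^c$. By (4.5), the difference is
$$O\big(g_kZ^O_k\ell_k^{-\Delta}(CL^{-3/2})^{K-k}\big).$$
Since $\Delta\le1$, the sum over $k<K$ is dominated by its last term. Thus, in sup norm,
$$M^{\{j\}}=m_j+Z_K^{O_j}\big(\overline{\varphi^j_K}+O(g_K\ell_K^{-\Delta})\big),$$
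where $m_j$ is the sum over $k<K$ of the constants on $\mathbb Z^2$. For a spin these constants vanish by parity. For an energy they are $O(g_kZ^O_k/\ell_k)$, so we may extend the sum to all $k$.

*Several spins.* Let $|P|\ge2$. We show by induction on $|P|$ that the $P$-derivative of $R(H_k^V)$ has norm $O(g_k\prod_{j\in P}Z_k^{O_j}a_k)$.

Apply the chain rule. The term linear in $\partial_PH_k^V$ is contracted by $(CL^{-3/2})^{|P|-1}+O(g_k)$, because its labels have at least $|P|$ points. This factor is at most $8^{-|P|}L^{-|P|/8}$ for all $k$ if $n=2$, and for all large $k$ if $g_k\to0$. Every other term carries a factor $O(g_k)$, except $R^{(|P|)}(0)$ applied to the families $\varphi_k^j$. That term vanishes, since these families are too far apart to interact in (3.2). This completes the induction.

By (4.5), it follows that $\|M^P\|_\infty=O(g_K\prod_{j\in P}Z_K^{O_j}\ell_K^{-1/8})$.

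*Conclusion.* Lemma 12 gives $\|\overline{H_K^V}\|_\infty=O(g_K)$, so we may replace $\tilde{\mathbb E}$ by $\mathbb E_V^+$ in (4.4). By the Markov property, $\mathbb E_V^+\prod_j\overline{\varphi^j_K}=\mathbb E_V^+\prod_j(O_j-\mathbb EO_j)$. This gives the formula.

*Large discs.* The diameter was used only to remove the tilt. So it suffices to prove that $\tilde{\mathbb E}F=\mathbb E^+_VF+O(g_K)$ when $\|F\|_\infty\le1$ and $F$ depends on spins within $O(\ell_K)$ of the centre.

Insert $F$ as a source at scale $K$, on one label of weight $O(1)$. Continue the flow to a scale $K'$ at which $V$ is $K'$-flat, with radius at least $100\ell_{K'}$ and $O(\ell_{K'})$. Let $F_k$ and $F_k^0$ be the linearized flows along $H^V$ and along $0$. On families localized at the centre, $\Pi\mathcal L$ has norm at most $CL^{-1/8}\le\frac1{16}$. Therefore
$$|F_k|=O(8^{K-k}),\qquad|F_k-F_k^0|=O(g_K4^{K-k}).$$
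Differentiate (4.3), taken between the scales $K$ and $K'$, for both flows, and subtract. The tilt remaining at scale $K'$ is $1+O(g_{K'})$, so the total difference is $O(g_K)$. ∎

Write $Z_k$ for the normalization of $\sigma_0$, and $Z_k'$ for that of a fixed edge. Apply Proposition 14 in a disc centred at a given site, or at the midpoint of a given edge. The left side does not depend on the site or edge. For energies, letting $K\to\infty$ shows that $m$ does not either. We conclude that, uniformly in $z$ and $a$,
$$Z_K^{\sigma_z}=Z_K(1+O(g_K)),\qquad Z_K^{\varepsilon_a}=Z_K'(1+O(g_K)).\tag{4.6}$$

A bond can be treated either as one source or as two spins. Apply both formulas in the discs of radii $\rho|v|$ and $2\rho|v|$ centred at $z$, with $\rho=\rho(L)$ large enough for flatness. Subtracting the results for the two discs eliminates $m$. By (1.1), the two nearest-neighbour expectations differ by an amount of order $\ell_h^{-1/4}$. Hence
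$$Z_h^{\sigma_z\sigma_{z+v}}=Z_h^2\,(1+O(g_h)).\tag{4.7}$$
This identity says that a long bond is renormalized only through its two endpoints.

### 4.3. Adding a bond

Let $h(v)$ be the largest $h\ge0$ with $200\ell_h\le|v|$, or $0$ if there is none. Fix $v$ and take $h=h(v)$. Suppose that $(\beta,J)$ is controlled by a positive sequence with $g_k=2^{h-k}g_h$ for $k\ge h$. Then $Z=\lim Z_k$ exists and equals $Z_h(1+O(g_h))$.

Increase $J$ by $\tau$ at the four rotations of $v$. Lemma 11 lets us apply the implicit function theorem in the space of trajectories with $\sup_k2^k\|H_k\|<\infty$. It gives a smooth function $\beta(\tau)$ for which the trajectory stays in this space. A dot denotes the derivative in $\tau$. A superscript $0$ denotes the same quantity computed at $(\beta_0,0)$. Put $\zeta(v)=\dot Z^0$.

**Proposition 15.** *With $\Theta=Z^2|v|^{7/4}$, we have*
$$\|\dot H_k\|=O(4^{-|k-h|}\Theta),\qquad\dot\beta=O(4^{-h}\Theta),\qquad\dot Z_k/Z_k=O(4^{k-h}\Theta)\quad(k\le h),$$
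*and*
$$\dot Z/Z=Z^2\zeta(v)+O(g_h\Theta).\tag{4.8}$$

*Proof.* We first show that
$$\|\dot H^0_k\|=O(8^{-|k-h|}|v|^{7/4}),\qquad\|\dot H_k-Z^2\dot H_k^0\|=O(4^{-|k-h|}g_h\Theta).\tag{4.9}$$

For $k\le h$, let $P_k$ be the sum of the families $D_k$ over all the added bonds. Put $P_k=0$ for $k>h$. There are $2\ell_k^2$ such bonds modulo $\mathbb L_k$, and $\ell_k^2a_k=O(|v|^{7/4}L^{-(h-k)/4})$. By Lemma 13 and (4.7), the normalization of each bond at scale $k$ is $Z^2(1+O(4^{h-k}g_h))$. So $P_k$ satisfies (4.9). For $h=0$ this is immediate.

The difference $G_k=\dot H_k-P_k$ is the bounded solution of
$$G_0=\dot\beta T,\qquad G_{k+1}=\mathcal A_kG_k+\mathbf 1_{k=h}\,\mathcal A_hP_h .$$
Let $\gamma_k=L^{(k-h)/2}$ for $k\le h$, and $\gamma_k=8^{h-k}$ for $k\ge h$. Lemma 11 gives $\|G^0_k\|=O(\gamma_k|v|^{7/4})$.

The family $G_k-Z^2G_k^0$ solves a system of the same form, with forcing
$$Z^2(\mathcal A_k-\mathcal L)G_k^0+\mathbf 1_{k=h}\big(\mathcal A_hP_h-Z^2\mathcal LP_h^0\big)=O(2^{|k-h|}\gamma_k\,g_h\Theta).$$
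Apply Lemma 11 with the weights $2^{|k-h|}\gamma_k$. This proves (4.9) and the bound on $\dot\beta$.

Now differentiate (4.2) for the source $\sigma_0$:
$$\dot Q_{k+1}=N_k\dot Q_k+\Pi R''(0)[\dot H_k,\varphi_k]+O(g_k)\big(|\dot Q_k|+a_k\|\dot H_k\|\big).$$
At $(\beta_0,0)$ the last term is absent. By (4.1) and (4.9),
$$|\dot Q_k|=O(4^{-|k-h|}a_k\Theta),\qquad|\dot Q_k-Z^2\dot Q_k^0|=O(2^{-|k-h|}a_k\,g_h\Theta).$$
Since $\dot Z_k/Z_k=\sum_{j<k}c_j(\dot Q_j)/(1+c_j(Q_j))$, the remaining claims follow. ∎

**Lemma 16.** *As $|v|\to\infty$, $\ \zeta(v)\sim-2\mathsf C\mathfrak b\,|v|^{7/4}$. Moreover $\mathfrak b>0$.*

The proof is in Appendix B.

### 4.4. Proof of Theorem 3

Start from $(\beta_0,0)$. Raise the couplings from $0$ to $J(v)$, one rotation orbit at a time, in order of length. *Stage $h$* consists of the orbits with $h(v)=h$, and during it we use the range index $h$.

Let $\Sigma$ be the current value of $1+\sum|v|^{7/4}J(v)$. Let $\Sigma_h$ be its value at the end of stage $h$, with $\Sigma_{-1}=1$. Put $\alpha_h=\Sigma_h/\Sigma_{h-1}-1$. Admissibility gives $\alpha_h=O(\lambda_0)$.

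We claim that $\beta$ can be adjusted so that, throughout stage $h$, the model is controlled by
$$g_k^{(h)}=M\sum_{j\le h}2^{-|k-j|}\alpha_j .$$
Here $M$ is a large constant, and $\lambda_0$ is chosen small after $M$. Stages in which no coupling has yet been raised are trivial.

Suppose that the claim holds up to some time. Since $\dot\Sigma=4|v|^{7/4}$, equation (4.8) reads
$$\frac{d(Z^{-2})}{d\Sigma}=-\frac{\zeta(v)}{2|v|^{7/4}}+O\big(g_h^{(h)}\big).\tag{4.10}$$
By Lemma 16, the right side lies in $[\mathsf C\mathfrak b/2,\,2\mathsf C\mathfrak b]$ once $|v|$ exceeds a fixed constant. Shorter bonds change $\Sigma$ and $Z^{-2}$ by $O(\lambda_0)$. Therefore
$$Z^{-2}\asymp\Sigma,$$
with constants independent of $M$.

It follows that $\int\Theta\,d\tau=O(\alpha_j)$ over stage $j$. We integrate the first bound of Proposition 15, recalling that the norms decrease with $h$. This gives
$$\|H_k\|=O\Big(\sum_{j\le h}4^{-|k-j|}\alpha_j\Big)\le\tfrac12g_k^{(h)}$$
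if $M$ is large. The derivative bounds give a limit at the end of any time interval, and the implicit function theorem then continues the path. This proves the claim.

Let $\beta^{(h)}$ and $Z^{(h)}$ be the values at the end of stage $h$. By Lemma 11, applied to the difference of two trajectories, a tail of finite range has at most one $\beta$ with $\sup_k\|H_k\|\le g_*$. So $\beta^{(h)}(tJ)$ is continuous in $t$, by the implicit function theorem. Also $\beta^{(h)}-\beta^{(h-1)}=O(4^{-h}\lambda_0)$. Thus $\beta^{(h)}$ converges uniformly to a limit $\beta_*=\beta_0+O(\lambda_0)$, which proves (1).

Admissibility implies $\sum|v|^{3/2}J(v)<\infty$. Hence $H_0$, and then every $H_k$, converges as $h\to\infty$ in the norm with range index $\infty$. So $(\beta_*,J)$ is controlled by $g_k=g_k^{(\infty)}$. We have $\alpha_j\to0$ if $S$ is slowly varying, and $\sum\alpha_j<\infty$ if $S$ is bounded. With Lemma 13, this proves (2).

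At the end of stage $k$ we have $Z_k=Z^{(k)}(1+O(g_k))$. By Proposition 15, the later stages change $\log Z_k$ by $O(\sum_{h>k}4^{k-h}\alpha_h)=O(g_k)$. This gives $Z_k^{-2}\asymp\Sigma_k\asymp S(\ell_k)$. If $S$ is unbounded and slowly varying, the right side of (4.10) tends to $\mathsf C\mathfrak b$, and integrating it gives the rest of (3).

Finally, (4) and (5) follow from Proposition 14 and (4.6). For (5), first take $\delta\ell_K$ of a small fixed order, depending on $\Omega$ and the points. By (2), a bounded change of $K$ does not affect the conclusion. ∎

## Appendix A

We prove Proposition 6. We may assume that $r$ and $R/r$ are large; the other cases follow by enlarging $r$ or $C$.

**The Kac–Ward matrix.** Consider the contour representation of the model in a large box $\Lambda_N$ with plus boundary condition. We allow arbitrary weights $x_e>0$ on the dual edges, the critical weight being $\sqrt2-1$. An oriented dual edge $e$ has a midpoint $z_e$, a direction $\nu_e\in\{\pm1,\pm i\}$ and a reversal $\bar e$.

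Let $\mathsf T(e,e')=e^{i\theta/2}$ if $e'$ continues $e$ with turning angle $\theta\in\{0,\pm\frac\pi2\}$, and $\mathsf T(e,e')=0$ otherwise. Put
$$\mathsf K(e,e')=\nu_e\big(x_e^{-1}\mathbf 1_{e'=\bar e}-\mathsf T(\bar e,e')\big),\qquad\mathsf G=\mathsf K^{-1}.$$
The matrix $\mathsf K$ is antisymmetric, and a quarter turn multiplies it by $i$. We use two known facts [KW52; Lis14, Section 1].

- We have $\det\mathsf K=\pm\mathcal Z^2\prod x_e^{-2}$, where $\mathcal Z$ is the contour partition function.
- For distinct critical edges, $\mathsf G(e,e')$ is a bounded multiple of $\mathcal Z^{-1}\sum_\gamma x^\gamma e^{i\mathbf W(\gamma)/2}$. The sum runs over contour configurations containing one prescribed half of each of the two edges, and $\mathbf W$ is the winding between them.

Where the weights are critical, solutions of $\mathsf Ku=0$ have three properties.

(a) The two equations for the vertical edges entering a vertex determine the two outgoing horizontal values from the vertical ones.

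(b) Each of the four components of $u$ is discrete harmonic, at a bounded distance from the non-critical edges. Indeed, the determinant of the symbol of $I-x\mathsf T$ is $(1+x^2)^2-2x(1-x^2)(\cos p_1+\cos p_2)$, which at criticality is a multiple of the symbol of the Laplacian.

(c) The solutions affine in $z$ are spanned by
$$1,\qquad\bar\nu,\qquad z+\frac\nu{2\sqrt2},\qquad\bar z\bar\nu+\frac{\bar\nu^2}{2\sqrt2}.$$
To see this, put $t_k=1+2\cos\frac{(2k+1)\pi}4$. For affine $f$,
$$\mathsf T(f\nu^k)=t_kf\nu^k+\tfrac12(t_k+t_{k+1})\,\partial f\,\nu^{k+1}+\tfrac12(t_k+t_{k-1})\,\bar\partial f\,\nu^{k-1},$$
and $t_0=t_{-1}=1/x$, while $t_1=t_2=1-\sqrt2$.

**Lemma 17.** *Let $\mathcal D$ be $\Lambda_{10r}$ or $\Lambda_{10r}\setminus\Lambda_r$. Suppose that the weights are critical in $\mathcal D$ and arbitrary elsewhere. Then $|\mathsf G(e,e')|\le C/r$ whenever $e,e'$ are at distance at least $r/2$ from each other and from $\mathcal D^c$.*

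*Proof.* Let $I,I'$ be horizontal rows of about $r/100$ sites, within $r/50$ of $e$ and $e'$ respectively. It suffices to prove that
$$\sum|\mathsf G(f,f')|^2\le C,\tag{A.1}$$
where the sum is over vertical dual edges $f$ crossing $I$ and $f'$ crossing $I'$. Indeed, we can then sum over the heights of the two rows, use (b) and the mean value inequality in each variable, and finish with (a).

Take two squares whose horizontal midlines have $I$ and $I'$ as middle thirds. Join their bottom sides by a corridor in $\mathcal D$, of width at least $cr$, made of boundedly many rectangles and otherwise avoiding the squares. Let $\Gamma$ be the lattice circuit bounding the union of the corridor and the two lower half-squares.

Let $\tau,\tau'$ be the spins on $I,I'$, and let $m,n$ be the spins on the two other arcs of $\Gamma$. Let $P_{m,n}(\tau,\tau')$ and $Q_{m,n}(\tau,\tau')$ be the partition functions of the inside and the outside of $\Gamma$, with the edges of $\Gamma$ shared equally. Then $\mathcal Z=\sum_{m,n}\langle Q_{m,n},P_{m,n}\rangle$, with the scalar product of $\ell^2$ in $(\tau,\tau')$.

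A configuration contributing to $\mathsf G(f,f')$ defines inside and outside spins. These are opposite on the arc from $f$ to $f'$ through $m$, and equal on the rest of $\Gamma$. Up to a fixed phase, $e^{i\mathbf W/2}$ is $-1$ to the number of contour edges crossing that arc [HS13, Appendix A]. This sign is the product of the outside spins at the two ends of the arc. Hence
$$|\mathsf G(f,f')|\le\frac C{\mathcal Z}\Big|\sum_{m,n}\big\langle Q_{m,n},(\chi_f\otimes\chi_{f'})P_{-m,n}\big\rangle\Big|.$$
Here the sites of $I$ are numbered towards $m$, the edge $f$ separates $j$ from $j+1$, and $\chi_f=\frac12(\tau_{j+1}\pm\tau_j)\mathsf F_j$, where $\mathsf F_j$ flips the spins of index greater than $j$. The operator $\chi_{f'}$ is defined in the same way on $I'$.

Each of $(\tau_j\mathsf F_j)_j$ and $(\tau_{j+1}\mathsf F_j)_j$ is an anticommuting family of orthogonal matrices, symmetric in the first case and antisymmetric in the second. So, for real vectors $p,q$,
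$$\sum_f\langle q,\chi_fp\rangle^2\le C\|p\|^2\|q\|^2 .$$

Conditioning on the spins off the two lower half-squares writes $P_{m,n}$ as a sum of products $p\otimes p'$ of positive vectors. By Lemma 4, each $p$ is pointwise comparable to a multiple of one fixed vector, namely the one obtained with plus spins on the three outer sides. The same holds for $p'$. By reflection, $Q_{m,n}$ has such a decomposition with the same fixed vectors. Therefore the square root of the sum in (A.1) is at most
$$\frac C{\mathcal Z}\sum_{m,n}\|Q_{m,n}\|\,\|P_{-m,n}\|,\qquad\text{and moreover}\qquad\|Q_{m,n}\|\,\|P_{m,n}\|\le C\langle Q_{m,n},P_{m,n}\rangle .$$

It remains to show that $\|P_{-m,n}\|\le C\|P_{m,n}\|$. The square $\|P_{m,n}\|^2$ is a partition function on two copies of the inside glued along $\Gamma$. It is invariant under $(m,n)\mapsto(-m,-n)$. By (K2), with probability at least $c$, a dual circuit runs through the two copies of the corridor and separates the two arcs. Lemma 4 then gives the required bound. ∎

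**The determinant.** Let $\eta$ be a configuration on $\Lambda_r$ modulo the global flip, and let $\xi$ be a configuration outside $\Lambda_R$. Conditioning on $\eta$ or on $\xi$ is a limit of changes of weights, inside $\Lambda_r$ or outside $\Lambda_R$ respectively. All bounds below are uniform in these weights, so they pass to the limit along a subsequence.

Let $\mathsf K$ now be the critical matrix. Write the two changed matrices as $\mathsf K+\mathsf U$ and $\mathsf K+\mathsf U'$, and their inverses as $\mathsf G+\mathsf a$ and $\mathsf G+\mathsf b$. The kernels $\mathsf a$ and $\mathsf b$ solve the homogeneous equation in each variable wherever the weights are unchanged. Lemma 17 and the maximum principle give
$$|\mathsf a|\le C/r\ \text{ on }(\Lambda_{7r}\setminus\Lambda_{3r})^2,\qquad|\mathsf b|\le C/R\ \text{ on }\Lambda_{R/2}^2 .$$

With $\mathsf t_0=(I+\mathsf{UG})^{-1}\mathsf U=-\mathsf{KaK}$, we have
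$$\Big(\frac{\mathbb P(\eta\mid\xi)}{\mathbb P(\eta)}\Big)^2=\frac{\det(\mathsf K+\mathsf U+\mathsf U')\det\mathsf K}{\det(\mathsf K+\mathsf U)\det(\mathsf K+\mathsf U')}=\det(I+\mathsf t_0\mathsf b).$$

Let $\chi$ be a $1/r$-Lipschitz cutoff, equal to $1$ on $\Lambda_{4r}$ and to $0$ outside $\Lambda_{6r}$. Put $\mathsf D=\mathsf K\chi-\chi\mathsf K$. Then $\mathsf t_0=\chi\mathsf t_0\chi$. Also $\chi\mathsf{Kb}=\mathsf{bK}\chi=0$, so $\mathsf K\chi\mathsf b\chi\mathsf K=-\mathsf{DbD}$. By cyclicity, the determinant equals $\det(I+\mathsf{tb})$, where $\mathsf t=\mathsf{DaD}$. This matrix is antisymmetric, is supported in $\Lambda_{7r}^2$, and satisfies $\sum|\mathsf t(e,e')|\le Cr$. Consequently
$$\frac{\mathbb P(\eta\mid\xi)}{\mathbb P(\eta)}=1+\tfrac12\operatorname{tr}\mathsf{tb}+\tfrac18(\operatorname{tr}\mathsf{tb})^2-\tfrac14\operatorname{tr}\big((\mathsf{tb})^2\big)+O\big((r/R)^3\big).\tag{A.2}$$

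**Taylor expansion.** By (b), the differences of $\mathsf b$ of order $j$ are $O(R^{-1-j})$ on $\Lambda_{R/4}^2$. Let $\bar{\mathsf b}$ be the average of $\mathsf b$ over the four rotations of $\xi$. A quarter turn multiplies $\bar{\mathsf b}$ by $-i$.

The first-order Taylor polynomial of $\bar{\mathsf b}$ satisfies antisymmetry, this rotation rule and the equation $\mathsf Ku=0$, up to errors $O(R^{-3})$ in its coefficients. These are finitely many linear conditions, so the polynomial is within $O(R^{-3})$ of an exact solution. A quarter turn multiplies the four functions in (c) by $1,-i,i,-1$. Hence the exact solutions of total degree at most one are the multiples of $\mathsf b_0=1\wedge\bar\nu$.

The same argument at order zero applies to $\mathsf b$ itself. So there is $\kappa(\xi)=O(1/R)$, independent of $r$, such that on $\Lambda_{7r}^2$
$$\mathsf b=\kappa\mathsf b_0+O(rR^{-2}),\qquad\bar{\mathsf b}=\kappa\mathsf b_0+O(r^2R^{-3}).$$

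Since $\mathsf t$ is antisymmetric and $\mathsf b_0$ is a single wedge product, $(\operatorname{tr}\mathsf{tb}_0)^2=2\operatorname{tr}((\mathsf{tb}_0)^2)$. The quadratic terms in (A.2) therefore add up to $O((r/R)^3)$. Multiply (A.2) by $\mathbb P(\eta)F(\eta)$, sum over $\eta$, and let $N\to\infty$ along a diagonal subsequence. We obtain
$$\mathbb E[F\mid\xi]=\mathbb EF+\kappa(\xi)\,\theta(F)+O\big((r/R)^2\big),$$
where $\theta(F)=O(r)$ depends neither on $R$ nor on $\xi$. If $F$ is invariant under quarter turns, we may replace $\mathsf b$ by $\bar{\mathsf b}$ in the linear term, and the error becomes $O((r/R)^3)$.

Apply this to $\bar\varepsilon_0$, with $r$ fixed. By (K1), $\mathbb E^+_{\Lambda_R}\bar\varepsilon_0\asymp1/R$, so $\theta(\bar\varepsilon_0)\ne0$. All the stated bounds now hold with
$$c_\varepsilon(F)=\frac{\theta(F)}{\theta(\bar\varepsilon_0)}=\lim_{R\to\infty}\frac{\mathbb E^+_{\Lambda_R}F-\mathbb EF}{\mathbb E^+_{\Lambda_R}\bar\varepsilon_0}.$$
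This formula shows that $c_\varepsilon$ is linear and invariant under $\mathbb E_B$. With (K1), it gives $c_\varepsilon(\varepsilon_a)=1$ for every edge. Finally, expanding the translate of $F$ by $x$ around $x$ shows that its coefficient is $c_\varepsilon(F)c_\varepsilon(\bar\varepsilon_x)=c_\varepsilon(F)$. ∎

## Appendix B

We prove Lemma 16. Let $F=\frac12\sum_{v'}\sigma_0\sigma_{v'}$, summed over the four rotations $v'$ of $v$. Let $G=F-c_\varepsilon(F)\bar\varepsilon_0$, and let $G_y$ be its translate by $y$.

For large $k$, the family $\dot H^0_k=\mathcal L^k\dot H^0_0$ lives on singletons, and each term has energy coefficient $\ell_k^2(c_\varepsilon(F)+2\dot\beta^0)$. Boundedness forces $2\dot\beta^0=-c_\varepsilon(F)$. The first-order perturbation is therefore $\sum_yG_y$, up to a constant.

**A lattice formula.** Averaging the five spins of $F$ over boxes of radius $|v|/10$ gives a function of size at most $C|v|^{-1/4}$, still invariant under quarter turns. By Proposition 6,
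$$|c_\varepsilon(F)|\le C|v|^{3/4},\qquad\|\mathbb E_{\Lambda_d(y)}G_y-\mathbb EG\|_\infty\le C|v|^{11/4}d^{-3}\quad(d\ge2|v|).\tag{B.1}$$

Let $V$ be a $K$-flat disc centred at $0$, of radius $\rho\asymp\ell_K$. Along the path starting at $(\beta_0,0)$ we may take $g_K\le C_v\tau2^{-K}$. Divide the error in Proposition 14 by $\tau$ and let $\tau\to0$. This gives
$$\zeta(v)=\lim_{K\to\infty}\sum_y\frac{\operatorname{Cov}_V^+(\sigma_0,G_y)}{\mathbb E^+_V\sigma_0},$$
where bonds leaving $V$ are omitted from $G_y$.

Suppose that $|y|>\rho/2$ and that $y$ is at distance $d$ from $\partial V$. By (B.1) and repeated use of Proposition 8, the summand is at most $C_v(1+d)^{-3}((1+d)/\rho)^{3/2}$. These terms add up to at most $C_v\rho^{-1/2}$.

Suppose that $10|v|\le|y|\le\rho/2$. Average $\sigma_0$ and $G_y$ over boxes of radius $|y|/5$, and apply Proposition 5 to the product. The summand is then at most $C|v|^{11/4}|y|^{-3}$. By dominated convergence,
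$$\zeta(v)=\sum_{y\in\mathbb Z^2}\big(c_\sigma(\sigma_0G_y)-\mathbb EG\big).\tag{B.2}$$

**The scaling limit.** For $|y|\le10|v|$, the same averaging bounds the summand of (B.2) by
$$C|v|^{3/4}(1+|y|)^{-1}+C\sum_{v'}(1+|y+v'|)^{-1/4}.$$
After rescaling $y$ by $|v|$, all these bounds are integrable.

Pass to a subsequence along which $v/|v|$ and $|v|^{-3/4}c_\varepsilon(F)$ converge. The uniformity in Proposition 5 allows us to exchange the limit defining $c_\sigma$ with the scaling limit. Formula (1.1) for $n=3$ and $n=1$ then gives
$$|v|^{1/4}c_\sigma(\sigma_0\sigma_y\sigma_{y+v})\to\mathsf C\,\Psi,\qquad\Psi=\frac{\sqrt{(r_1+r_2+1)/2}}{(r_1r_2)^{1/4}},$$
where $r_1=|y|/|v|$ and $r_2=|y+v|/|v|$.

By covariance under dilations and rotations, the energy term converges to a multiple of $1/r_1$. Since $\Psi=1+\frac1{4r_1}+O(r_1^{-2})$, the cubic decay of the summand fixes this multiple. The four rotations contribute equally, so
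$$|v|^{-7/4}\zeta(v)\to2\mathsf C\lim_{\rho\to\infty}\int_{r_1<\rho}\Big(\Psi-1-\frac1{4r_1}\Big)\,d^2y .$$

**The integral.** The integrand is $O(r_1^{-2})$, so we may replace the discs by the ellipses $r_1+r_2<2\rho$. By symmetry, we may then replace $\frac1{4r_1}$ by $\frac1{8r_1}+\frac1{8r_2}$.

In elliptic coordinates $(\mu,\nu)$ we have $r_1+r_2=\cosh\mu$. The area element is $p\,d\mu\,d\nu$, where
$$p=r_1r_2=\tfrac1{16}e^{2\mu}\big|1-e^{-2(\mu+i\nu)}\big|^2 .$$
The integrand becomes $\cosh(\mu/2)\,p^{3/4}-p-\frac18\cosh\mu$. By Parseval's identity, its mean over $\nu\in[0,2\pi]$ is
$$\frac1{16}\Big(\sum_{n\ge1}\binom{3/4}n^2\big(e^{(2-4n)\mu}+e^{(1-4n)\mu}\big)-e^{-2\mu}-e^{-\mu}\Big).$$
Integrating over $\mu>0$ and multiplying by $2\pi$ gives $-\mathfrak b$. This value does not depend on the subsequence.

Finally, $\sum_{n\ge1}\big|\binom{3/4}n\big|=1$. So the series in the definition of $\mathfrak b$ is at most $\frac56$, and $\mathfrak b>0$. ∎
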